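\documentclass{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Exponential mixing of equilibrium states]{Exponential mixing of
equilibrium states and logarithm law for singular hyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study singular-hyperbolic attractors of smooth three-dimensional flows
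which contain a singularity and whose stable manifolds are dense. This class
includes the classical Lorenz attractor and every such attractor of a
Kupka--Smale flow. We prove that each H\"older potential whose pressure
exceeds its values at the singularities has a unique equilibrium state, and
that the flow mixes exponentially fast with respect to it. In particular this
holds for the measure of maximal entropy.

No smoothness of the stable foliation, dissipativity or nonresonance is
assumed. A logarithm law for all these measures follows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A chaotic flow has many invariant measures. The thermodynamic formalism
selects among them the \emph{equilibrium states} of H\"older potentials, of
which the physical measure and the measure of maximal entropy are the main
examples. Once such a measure is known to exist, the basic quantitative
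question is how fast the flow mixes it.

This is much harder for a flow than for its Poincar\'e maps, because nothing
expands or contracts along the orbits. A suspension over an exponentially
mixing map can mix arbitrarily slowly \cite{Ru,Po}. For Anosov flows the
method for overcoming this is due to Dolgopyat \cite{Do}. Tsujii and Zhang
\cite{TZ} proved exponential mixing for all H\"older equilibrium states of
smooth mixing Anosov flows in dimension three; see also \cite{DV} for some
Axiom A attractors.

In this paper we treat \emph{singular-hyperbolic attractors}, the class
modelled on the Lorenz attractor. Araujo, Galatolo and Pacifico \cite{AGP}
obtained exponential decay of correlations for their Poincar\'e maps, with
respect to physical measures and under a nonresonance condition. They deduced a
logarithm law, and left open the speed of mixing of the flow.

For the physical measure, exponential mixing of the flow was later proved in
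cases where the strong stable foliation is smooth \cite{AV,AM1,AT}, among them
the classical Lorenz attractor. Without that smoothness, Araujo and Melbourne
\cite{AM2} proved superpolynomial mixing for an open and dense set of flows,
and remarked that exponential rates seemed out of reach. For other equilibrium
states less is known. Uniqueness was proved by Pacifico, Yang and Yang
\cite{PYY} for the Lorenz attractor and for an open and dense set of
sectional-hyperbolic attractors. Li and Liu \cite{LL} point out that the rate
of mixing of general equilibrium states of singular flows was open even for
the Lorenz attractor. They prove superpolynomial mixing for open and dense
sets of flows, by a perturbation argument.

We prove that the rate is exponential, and we do not perturb the flow. The
oscillation which is needed is produced by the singularity.

\subsection{Statement of the results}

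Let $X$ be a $C^\infty$ vector field on a compact three-manifold, with flow
$X_t$. An \emph{attractor} is a compact set $\Lambda$, not reduced to one
orbit, which contains a dense forward orbit and is the maximal invariant set of
a trapping region. It is \emph{singular-hyperbolic} if its singularities are
hyperbolic and there are a continuous invariant splitting
$T_\Lambda M=E^s\oplus E^{cu}$, with $\dim E^s=1$, and constants
$C,\lambda>0$ such that for $t\ge0$
\[
\|DX_t|E^s\|\le Ce^{-\lambda t},\qquad
\|DX_t|E^s\|\,\|(DX_t|E^{cu})^{-1}\|\le Ce^{-\lambda t},\qquad
|\det DX_t|E^{cu}|\ge C^{-1}e^{\lambda t}.
\]
\emph{We always assume that $\Lambda$ contains a singularity.}

For a regular point $p\in\Lambda$ let $W^{ss}(p)$ be its strong stable
manifold and let $W^s(p)=\bigcup_{t\in\RR}X_tW^{ss}(p)$. For a singularity
$\sigma$ let $W^s(\sigma)$ be its stable manifold. The two branches of the
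unstable manifold of $\sigma$ are its \emph{separatrices}. A \emph{critical
element} is a singularity or a periodic orbit. A \emph{$cu$-arc} is an open
$C^1$ arc of regular points of $\Lambda$, tangent to $E^{cu}$ and transverse
to $X$. We say that $\Lambda$ is \emph{$s$-minimal} if $W^s(p)$ meets every
$cu$-arc, for every $p\in\Lambda$.

The pressure of $\phi:\Lambda\to\RR$ is
$P(\phi)=\sup_\nu\big(h_\nu(X_1)+\int\phi\,d\nu\big)$, taken over the
invariant probability measures on $\Lambda$. An \emph{equilibrium state} is a
measure attaining the supremum.

\begin{maintheorem}\label{thA}
Let $\Lambda$ be an $s$-minimal singular-hyperbolic attractor, and let
$\phi:\Lambda\to\RR$ be a H\"older function such that
\begin{equation}\label{gap}
\phi(\sigma)<P(\phi)\quad\text{for every singularity }\sigma\in\Lambda .
\end{equation}
Then $\phi$ has a unique equilibrium state $\mu$. For every $\alpha\in(0,1]$
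there are $C,c>0$ such that
\[
\Big|\int A\cdot(B\circ X_t)\,d\mu-\int A\,d\mu\int B\,d\mu\Big|
\le Ce^{-ct}\|A\|_{C^\alpha}\|B\|_{C^\alpha},
\qquad t\ge0,\quad A,B\in C^\alpha(\Lambda).
\]
\end{maintheorem}

Condition \eqref{gap} is the pressure gap of \cite{PYY,LL}. It says only that
no Dirac mass at a singularity is an equilibrium state. The hypothesis on
$\Lambda$ is also mild.

\begin{maintheorem}\label{thB}
Let $\Lambda$ be a singular-hyperbolic attractor.
\begin{enumerate}
\item If no separatrix in $\Lambda$ lies in the stable manifold of a critical
element, in particular if $X$ is Kupka--Smale, then $\Lambda$ is $s$-minimal.
\item If $\Lambda$ is $s$-minimal, $Y$ is smooth and $C^1$ close to $X$, and
the continuation of $\Lambda$ for $Y$ is an attractor, then it is $s$-minimal.
\item Geometric Lorenz attractors with a locally eventually onto Lorenz map
are $s$-minimal. So is the attractor of the Lorenz equations at the classical
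parameters.
\end{enumerate}
\end{maintheorem}

Thus, in any open set of smooth vector fields with a singular-hyperbolic
attractor, Theorem~\ref{thA} applies to an open and dense subset, and this
subset does not depend on the potential.

\begin{corollary}\label{cor1}
On every $s$-minimal singular-hyperbolic attractor, and in particular on the
classical Lorenz attractor, the measure of maximal entropy is unique and
exponentially mixing. The physical measure is also exponentially mixing.
\end{corollary}

We also extend the logarithm law of \cite{AGP} from the physical measure to
all these equilibrium states, with no condition on the eigenvalues at the
singularities. Let
$\tau_r(p,p_0)=\inf\{t\ge0:X_tp\in B_r(p_0)\}$.

\begin{corollary}\label{cor2}
In the setting of Theorem~\ref{thA}, let $p_0\in\Lambda$ be a regular point at
which $d_\mu(p_0)=\lim_{r\to0}\log\mu(B_r(p_0))/\log r$ exists and is finite.
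Then
\[
\lim_{r\to0}\frac{\log\tau_r(p,p_0)}{-\log r}=d_\mu(p_0)-1
\qquad\text{for $\mu$-almost every }p.
\]
\end{corollary}

\begin{remark}
We do not treat potentials with $P(\phi)=\phi(\sigma)$, nor attractors which
are not $s$-minimal. The fact that $E^s$ is one-dimensional is used in an
essential way in Section~\ref{sec:template}.
\end{remark}

The proof studies a function, the \emph{template}, which records how the
strong unstable direction turns along a strong stable leaf. The template and
the polynomials of bounded degree span a finite-dimensional space which is
reproduced exactly by the dynamics. The long time that orbits spend near a
singularity prevents the template from being a polynomial. At small scales the
temporal distance between invariant leaves is a multiple of the template plus a
polynomial. We have no control on this polynomial, and it may be by far the
larger term. We show that no choice of it can cancel the oscillation caused by
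the template. This avoids both the smoothness of the foliation and any doubling
property of the measure.

Several ideas come from earlier work. Templates were introduced by Tsujii
\cite{Ts} and developed in \cite{TZ}; Leclerc \cite{Le} used them on Cantor
sets. Using the singularity to rule out integrability goes back to
\cite{LMP,AV,AMV}. Section~\ref{sec:tree} combines Dolgopyat's majorants, used
as by Dyatlov and Jin \cite{DJ}, with the counting argument of Erd\H os and
Kahane \cite{Ka}. Its conclusion is a flattening estimate in the spirit of
\cite{Kh,BKS}. The charts scaled by the speed of the flow are Liao's; see
\cite{GY}. The proof of exponential tails follows the principle behind strong
positive recurrence \cite{BCS,LL}.

\subsection{Organization of the text}

Section~\ref{sec:tree} proves an abstract estimate for oscillatory integrals.
Section~\ref{sec:sh} builds an inducing scheme for the attractor, and
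Section~\ref{sec:eq} describes the equilibrium state in this scheme. The
template is studied in Section~\ref{sec:template}. Theorem~\ref{thA} is proved
in Section~\ref{sec:decay}, Theorem~\ref{thB} and Corollary~\ref{cor1} in
Section~\ref{sec:min}, and Corollary~\ref{cor2} in Section~\ref{sec:log}. The
main notation is listed in Section~\ref{sec:not}.

The constants $C,c,\delta>0$ and $\theta\in(0,1)$ may change from line to
line. We write $a\asymp b$ for $C^{-1}b\le a\le Cb$.

\section{Oscillatory integrals with phases in a finite-dimensional space}
\label{sec:tree}

Let $\cA$ be a countable alphabet, with a function $\tau:\cA\to[1,\infty)$ and
weights $p_a>0$ such that $\sum_ap_ae^{c_0\tau(a)}<\infty$ for some $c_0>0$.
Let $\Sigma^-$ be the set of left-infinite sequences, which we call
\emph{pasts}. For a word $v$, let $[v]$ be the set of pasts ending with $v$.
Juxtaposition denotes concatenation.

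Let $m$ be a probability measure on $\Sigma^-$. Let $V$ be a $d$-dimensional
space of bounded continuous real functions on $\Sigma^-$, taken modulo
constants. Write $\|f\|_v$ for the oscillation of $f$ on $[v]$, and $\|f\|$ for
its oscillation on $\Sigma^-$. We assume that there are a constant $C_0\ge1$, a
sequence $\varrho_k\to0$ and pasts $\xi_1,\dots,\xi_N$ such that, for all
$f\in V$, all words $v,w$ and all letters $a$,
\begin{enumerate}
\item[(H1)] $C_0^{-1}p_a\le p(a|v):=m[av]/m[v]\le C_0p_a$;
\item[(H2)] $\|f\|_v\le e^{C_0\tau(a)}\|f\|_{av}$;
\item[(H3)] $\|f\|_{wv}\le\varrho_{|w|}\|f\|_v$;
\item[(H4)] $\|f\|_v\le C_0\max_{i,j}|f(\xi_iv)-f(\xi_jv)|$.
\end{enumerate}
By (H2) each $\|\cdot\|_v$ is a norm on $V$. These norms need not be
comparable to multiples of one another uniformly in $v$.

\begin{proposition}\label{flat}
For every $\eps>0$ there are $C,\delta>0$, depending only on $\eps$, $d$ and
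the data in \textup{(H1)--(H4)}, with the following property. For $R\ge1$ and
every probability measure $\eta$ on $\{f\in V:\|f\|\le R\}$,
\[
\int\Big|\int e^{if}\,dm\Big|^2d\eta(f)\le
CR^{-\delta}+CR^{\eps}\sup_{g\in V}\eta\{f:\|f-g\|\le1\}.
\]
\end{proposition}

\begin{proof}
Put $c_1=1/(2C_0)$. We group the letters into blocks of a fixed length $\ell$
such that $\varrho:=\varrho_\ell\le c_1/200$, and take the blocks as the new
letters. Conditions (H1) and (H2) persist with other constants. Choose a point
$\xi_v\in[v]$ for each word $v$, and let $\cB$ be the finite set of last
letters of the $\xi_i$. By (H3) and (H4),
\begin{equation}\label{test}
c_1\|f\|_v\le\max_{a,a'\in\cB}|f(\xi_{av})-f(\xi_{a'v})|\le\|f\|_v .
\end{equation}

\emph{Step 1: majorants.} Let $F_v(f)$ be the $m$-average of
$e^{i(f-f(\xi_v))}$ over $[v]$. Then
\[
F_v(f)=\sum_ap(a|v)z_a(f),\qquad
z_a(f)=e^{i(f(\xi_{av})-f(\xi_v))}F_{av}(f).
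\]
Let $|DF_v|_v$ be the norm of the derivative of $F_v$ relative to
$\|\cdot\|_v$, and define
\[
N_v=\max\{|F_v|,\tfrac14|DF_v|_v\},\qquad
H_v(f)=\sup_{g\in V}e^{-\|f-g\|_v}N_v(g),\qquad
M_v=\Big(\sum_ap(a|v)H_{av}^2\Big)^{1/2}.
\]
We have $0<H_v\le1$. The recursion gives $|F_v|\le M_v$ and
$|DF_v|_v\le(1+4\varrho)M_v\le2M_v$, so $N_v\le M_v$. Moreover
$M_v(g)\le e^{\varrho\|f-g\|_v}M_v(f)$. Hence $H_v\le M_v$. Given
$t\in(0,\frac12)$, we say that $f$ is \emph{resonant at $v$} if
$H_v(f)>(1-t)M_v(f)$.

\emph{Step 2: resonant phases are clustered.} We claim that for every $r>0$
there is $t>0$, independent of $v$, such that
\begin{equation}\label{cluster}
f,f'\text{ resonant at $v$ and }\|f-f'\|_v\le\tfrac12
\quad\Longrightarrow\quad\|f-f'\|_v\le r.
\end{equation}
If $f$ is resonant, the inequalities of Step 1 provide $g$ with
$\|f-g\|_v=O(t)$ and $|F_v(g)|>(1-t)M_v(g)$. At this point $g$,
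\[
\sum_ap(a|v)|z_a-F_v|^2+\sum_ap(a|v)\big(H_{av}^2-|z_a|^2\big)
=M_v^2-|F_v|^2\le2tM_v^2 .
\]
All terms are nonnegative, and $p(a|v)$ is bounded below for $a\in\cB$. So for
small $t$ and $a\in\cB$,
\[
z_a(g)=F_v(g)\big(1+O(\sqrt t)\big),\qquad H_{av}(g)\le2|F_{av}(g)|.
\]
Choose $g'$ in the same way for $f'$, and put $h=g'-g$. Then $\|h\|_v\le1$.
Integrating $DF_{av}$ along the segment from $g$ to $g'$ gives
\[
|F_{av}(g')-F_{av}(g)|\le4e^{\varrho}H_{av}(g)\,\varrho\|h\|_v
\le11\varrho\|h\|_v|F_{av}(g)|,\qquad a\in\cB.
\]
Comparing the ratios $z_a(g')/z_a(g)$ for two letters $a,a'\in\cB$, we find
\[
\big|e^{i(h(\xi_{av})-h(\xi_{a'v}))}-1\big|\le50\varrho\|h\|_v+O(\sqrt t).
\]
By \eqref{test} the left side is at least $\frac12c_1\|h\|_v$ for some pair
$a,a'$. Hence $\|h\|_v=O(\sqrt t)$, which proves \eqref{cluster}.

\emph{Step 3: counting along one past.} We may assume that $R$ is large. Let
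$n=\lceil\log_2R\rceil$. For a past $\xi$ let $v_j$ be the word formed by its
last $j$ letters. Let $k(f,\xi)$ be the number of $j<n$ such that $f$ is not
resonant at $v_j$. Iterating Step 1,
\begin{equation}\label{path}
\Big|\int e^{if}dm\Big|^2\le H_\emptyset(f)^2\le\int(1-t)^{2k(f,\xi)}\,dm(\xi).
\end{equation}
By (H2), $\|\cdot\|_{v_j}\le e^{\kappa_j}\|\cdot\|_{v_{j+1}}$, where $\kappa_j$
is a constant times the value of $\tau$ on the letter added to $v_j$. Let
$\eps_1>0$. By (H1) and the exponential Chebyshev inequality there is $L\ge1$
such that
\begin{equation}\label{big}
\sum_{j<n,\ \kappa_j>L}\kappa_j\le\eps_1n
\end{equation}
outside a set of pasts of measure $e^{-cn}$. Put $r=e^{-L}/2$ and take $t$
from Step 2.

Fix $\xi$ satisfying \eqref{big}, and a set $Z\subset\{0,\dots,n-1\}$ with at
most $\eps_2n$ elements. Consider the set of $f$ with $\|f\|\le R$ which are
resonant at $v_j$ for all $j\notin Z$. Its $v_n$-diameter is at most
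$2R\varrho^n\le r$. We split it successively for $j=n-1,\dots,0$. A piece of
$v_{j+1}$-diameter at most $r$ splits into at most $(5e^{\kappa_j})^d$ pieces
of $v_j$-diameter at most $r$. If $j\notin Z$ and $\kappa_j\le L$, then by
\eqref{cluster} it needs no splitting. So the set is covered by
$\exp\big(dn(3\eps_1+(L+2)\eps_2)\big)$ unit balls of $\|\cdot\|$.

Choose $\eps_1$ small, then $L$, and then $\eps_2$ small, and sum over the
possible sets $Z$. We find that $\{f:\|f\|\le R,\ k(f,\xi)\le\eps_2n\}$ is
covered by $CR^\eps$ unit balls. For all other $f$ the integrand in
\eqref{path} is at most $(1-t)^{2\eps_2n}$. Integrating \eqref{path} against
$\eta$ and using Fubini's theorem completes the proof.
\end{proof}

\section{Singular-hyperbolic attractors}\label{sec:sh}

From here to the end of Section~\ref{sec:decay}, $\Lambda$ is $s$-minimal.

\subsection{Preliminary facts}

We use the following standard properties \cite{AP,AM2}. The vector $X(p)$
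belongs to $E^{cu}_p$. Every singularity in $\Lambda$ has a two-dimensional
stable manifold, and its separatrices lie in $\Lambda$. Periodic orbits in
$\Lambda$ are hyperbolic saddles. The local strong stable manifolds are
$C^\infty$ curves. They vary continuously with the point of $\Lambda$ in each
$C^k$ topology \cite{HPS}, and H\"older continuously in the $C^0$ topology
\cite{PSW}. Finally, for a regular point $z\in\Lambda$, the curve $W^{ss}(z)$
contains points outside $\Lambda$ arbitrarily close to $z$ on both sides. This
is the fact behind the adapted cross-sections of \cite[Lemma 6.22]{AP}.

For a regular point $p\in\Lambda$ choose a surface $\Theta_p(u,s)$, with
uniformly bounded derivatives, such that $\Theta_p(0,\cdot)$ parametrizes
$W^{ss}_{loc}(p)$ by arc length from $p$ and $\partial_u\Theta_p(0,0)$ is a
unit vector of $E^{cu}_p$ orthogonal to $X(p)$. This can be done continuously
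in $p$, up to signs. The \emph{scaled chart} at $p$ is
\[
(u,s,t)\longmapsto X_t\,\Theta_p\big(|X(p)|u,|X(p)|s\big).
\]
In local coordinates the rescaled field $|X(p)|^{-1}X(p+|X(p)|\,\cdot\,)$ has
derivatives of each order bounded independently of $p$. So the charts have a
uniform domain, on which $X_1$ takes the form
\begin{equation}\label{chart}
(u,s,t)\mapsto\big(f_p(u,s),\,g_p(u,s),\,t+h_p(u,s)\big),
\qquad f_p(0,s)=h_p(0,s)=0 .
\end{equation}
These maps and their inverses are uniformly bounded in every $C^k$ norm. The
same holds for all times in $[0,2]$. The derivative of $(f_p,g_p)$ at the
origin is diagonal. After $n$ steps its entries $a_n$ (for $s$) and $b_n$ (for
$u$) satisfy
\begin{equation}\label{rates}
|a_n|=\|DX_n|E^s_p\|\frac{|X(p)|}{|X(X_np)|}\le Ce^{-\lambda n},\qquad
|b_n|=|\det DX_n|E^{cu}_p|\,\frac{|X(p)|^2}{|X(X_np)|^2}.
\end{equation}
The inequality is domination applied to the vector $X(p)\in E^{cu}_p$.

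\subsection{Good orbit segments}

An orbit segment $X_{[0,\tau]}p$ is \emph{$\kappa$-good} if
\[
|X(X_{\tau-t}p)|\ge\kappa e^{-\lambda t/4}\quad\text{for }0\le t\le\tau.
\]
A concatenation of $\kappa$-good segments is $\kappa$-good. Let $G_\kappa$ be
the compact set of points $q\in\Lambda$ such that every segment ending at $q$
is $\kappa$-good. An ergodic measure not carried by a singularity gives full
mass to $\bigcup_\kappa G_\kappa$. Indeed $\log|X|$ has bounded derivative
along orbits, so $t^{-1}\log|X(X_{-t}p)|$ converges almost everywhere, and by
recurrence the limit is $0$.

Along a $\kappa$-good segment in $\Lambda$ the maps \eqref{chart} can be made
uniformly hyperbolic. Suppose that there are $n$ steps, and let $b_{j,n}$ be
the product of the $u$-entries from step $j$ to the end. By \eqref{rates},
$|b_{j,n}|\ge C^{-1}\kappa^2e^{\lambda(n-j)/2}$. At step $j$ substitute
\[
u=\delta_j\tilde u,\qquad
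\delta_j=e^{\lambda(n-j)/4}|b_{j,n}|^{-1}\le C\kappa^{-2}.
\]
Each step now expands $\tilde u$ by $e^{\lambda/4}$. Since $f_p(0,s)=0$ and the
ratios $\delta_j/\delta_{j+1}$ are bounded, all derivatives remain bounded.
After a bounded rescaling of $s$, each step also contracts $s$. The
Hadamard--Perron theorem for sequences of maps \cite[Section 6.2]{KH} and the
usual distortion estimates therefore apply, on boxes whose size depends only on
$\kappa$. The change in the coordinate $t$ is a sum of terms $h(u_j,s_j)$.
Along a curve mapped across the last box these terms, and their first two
derivatives in the final coordinate $u$, are $O(e^{-c(n-j)})$.

Applied to infinite backward orbits, this gives each $q\in G_\kappa$ a strong
unstable curve $W^{uu}_{loc}(q)\subset\Lambda$, whose size and $C^2$ norm are
controlled by $\kappa$. It is a $cu$-arc. Its tangent line $E^u_q$ is invariant
under the flow and depends continuously on $q\in G_\kappa$.

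\subsection{The inducing scheme}\label{sec:scheme}

Let $\nu$ be an ergodic measure not carried by a critical element. Choose
$\kappa$ with $\nu(G_{5\kappa})>0$. Choose a point $z$ in the support of
$\nu|G_{5\kappa}$ which lies in the stable manifold of no critical element. We
work in the chart $(u,s,t)$ at $z$, with the cross-section
\[
D=\{|u|\le u_0,\ s_-\le s\le s_+,\ t=0\}.
\]
We first choose small $s_-<0<s_+$ with $(0,s_\pm,0)\notin\Lambda$. We then take
$u_0$ much smaller than the distance from these two points to $\Lambda$. The
segment $\{u=0\}$ of $D$ never returns to itself, since otherwise $z$ would be
asymptotic to a periodic orbit. So the least return time $\tau_0$ to $D$ tends
to infinity as $u_0\to0$.

Let $\Gamma\subset\Lambda$ be the projection of $W^{uu}_{loc}(z)$ to $D$ along
the flow. For $y\in\Gamma$ near $z$, the strong stable manifold of $y$ contains
a curve
\[
W_y=\{(u_y(s),s,t_y(s)):s_-\le s\le s_+\}.
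\]
Its projection $D_y$ to $D$ is a \emph{leaf}. For an interval $I\subset\Gamma$
let $D_I$ be the union of the leaves $D_y$ with $y\in I$. Below, $I$ is an open
interval containing $z$, so small that $D_I\subset\{|u|<u_0/2\}$.

A $C^2$ curve $u\mapsto(u,s(u),t(u))$, $|u|\le u_0$, lying over $D$ is
\emph{admissible} if $|s'|\le1$ and $|s''|,|t'|,|t''|$ are at most a large
constant depending on $\kappa$. Such curves are considered up to translation in
$t$. Horizontal segments are admissible.

\begin{lemma}\label{branch}
Let $\kappa'\in[\kappa/2,4\kappa]$, and let $p\in\Lambda\cap D_I$ return to
$D_I$ at time $\tau$ along a $\kappa'$-good segment. Then there are an open
interval $I_w\subset\Gamma$ with $p\in D_{I_w}$, and a continuous return time
$\tau_w$ on $D_{\overline{I_w}}$ with $\tau_w(p)=\tau$, such that
$F_w=X_{\tau_w}$ maps leaves into leaves and induces a homeomorphism
$\overline{I_w}\to\overline I$. Put
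\[
\tau(w)=\tau,\qquad U(w)=|I_w|,\qquad S(w)=\|DX_\tau|E^s_p\|.
\]
The following hold with constants independent of $p$ and $\tau$.
\begin{enumerate}
\item $|\tau_w-\tau|\le1$, and all the segments $X_{[0,\tau_w(q)]}q$ are
$\kappa'/2$-good.
\item $U(w)$ and $S(w)$ lie between $e^{-C\tau}$ and $Ce^{-c\tau}$, and $F_w$
contracts leaves by a factor $\asymp S(w)$.
\item Every admissible curve has a subarc which $X_\tau$ maps onto an
admissible curve. This subarc contains the part lying over $D_{I_w}$. That part
has length $\asymp U(w)$, and along it $F_w$ has derivative $\asymp1/U(w)$.
\item Two points of the subarc which are at distance $d$ at time $\tau$ are at
distance at most $Cde^{-c(\tau-t)}$ at time $t\in[0,\tau]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $s_\pm$ and $u_0$, the section $D$ lies well inside the first and
last boxes of the uniformly hyperbolic sequence constructed above. Since
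$\tau\ge\tau_0$ is large, the graph transform takes admissible curves to
admissible curves. The image curves pass close to $X_\tau p\in\Lambda$, so they
avoid the top and bottom of $D$. We define $I_w$ as the part of $\Gamma$ which
is mapped across $D_I$. The leaves through $I_w$ stay in the boxes and are
contracted into leaves. Items (2)--(4) are the distortion estimates for the
sequence; the lower bounds in (2) hold because $DX$ is bounded. The orbits
considered stay close to that of $p$ in the scaled charts, with a small total
shift in time. This gives (1).
\end{proof}

\begin{lemma}\label{nice}
The interval $I$ can be chosen arbitrarily small, with endpoints in the stable
manifold of a singularity, and such that no point of its two boundary leaves
returns to $D_I$.
\end{lemma}

\begin{proof}
Let $W^s_{loc}(\sigma)$ be a compact forward invariant local stable manifold.
Let $L_t$ be the set of $y\in\Gamma$ near $z$ with $X_ty\in W^s_{loc}(\sigma)$.
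These sets are closed, increase with $t$, and do not contain $z$. By
$s-$minimality their union is dense near $z$.

Suppose that $y\in L_t$ and that a point of $D_y$ returns to $D_{y'}$. Then
$X_ty'$ lies on the local strong stable manifold of a point $X_{t+t'}y$ with
$t'\ge\tau_0-1$, and is close to it. As $\tau_0$ is large, that point is close
to $\sigma$, and so $y'\in L_t$. It suffices to let $I$ be the component of the
complement of $L_t$ which contains $z$, for large $t$.
\end{proof}

A \emph{branch} is a map $F_w$ arising from a $\kappa$-good return. By
Lemma~\ref{nice}, $I_w$ contains no endpoint of $I$, so $I_w\subset I$. Suppose
that $I_w\cap I_{w'}\ne\emptyset$ for two different branches. The difference
$\tau_{w'}-\tau_w$ has constant sign on the common domain, say positive. Then
$I_{w'}\subset I_w$, since otherwise $F_{w'}$ would make a boundary leaf of
$D_I$ return to $D_I$.

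Let $\cA$ be the set of branches not preceded in this way by another one. We
call them \emph{letters}. Their domains are disjoint, and every branch is
either a letter or is preceded by one. A word $w$ in these letters defines a
composition $F_w$ whose orbit segments are $\kappa/2$-good. Its domain meets
$\Gamma\subset\Lambda$, so items (2)--(4) of Lemma~\ref{branch} hold for words
too. In particular $U(ww')\asymp U(w)U(w')$, and $\tau(w)$ is comparable to the
sum of the times of the letters of $w$.

\subsection{The coding}

Let $\Sigma^+$ be the set of right-infinite sequences, or \emph{futures}, and
let $\Sigma=\Sigma^-\times\Sigma^+$. Let $\sep(y,y')$ be the length of the
longest common prefix of two futures.

The intervals $I_w$ given by the prefixes of a future shrink to a point of
$I$. (The limit is not an endpoint, since boundary leaves return only finitely
often.) We identify the future with this point $y$. The images of admissible
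curves under the suffixes of a past $\xi$ converge to an admissible curve
$(u,s_\xi(u),t_\xi(u))$, which is a strong unstable curve. Its projection to
$D$ meets $D_y$ in one point $(u,s)$, which belongs to $G_{\kappa/2}$. Let
$\pi(\xi,y)$ be the point of $W_y$ above it, and define
\[
\psi(\xi,y)=t_\xi(u)-t_y(s),
\]
with the normalization $t_\xi(0)=0$. The points $X_{\psi(\xi,y)}\pi(\xi,y)$,
for fixed $\xi$, lie on one strong unstable curve. Also
$|\psi(\xi,y)-\psi(\xi,y')|\le C\theta^{\sep(y,y')}$.

Strong stable manifolds are invariant, so there is a roof function $r$
depending only on the future such that
$X_{r(ay)}\pi(\xi,ay)=\pi(\xi a,y)$. It satisfies $r(ay)=\tau(a)+O(1)$. Let
$r_n$ be its Birkhoff sums. Strong unstable curves are invariant as well, so
for a word $v$ of length $n$
\begin{equation}\label{roof}
r_n(vy)+\psi(\xi v,y)-\psi(\xi,vy)\quad\text{does not depend on }y.
\end{equation}
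In particular $|r(ay)-r(ay')|\le C\theta^{\sep(y,y')}$, uniformly in $a$.

The map $(\xi,y,t)\mapsto X_t\pi(\xi,y)$ is a semiconjugacy from the suspension
of the shift under $r$ to the flow. On a coded orbit, the crossings of $D$ at
which a letter starts are called \emph{markers}. A \emph{good visit} is a
passage through $G_\kappa\cap D_I$.

\begin{lemma}\label{greedy}
On a coded orbit every good visit is a marker. An orbit with good visits at
arbitrarily large positive and negative times has a canonical coding. The
coding restricted to a finite set of letters is finite-to-one.
\end{lemma}

\begin{proof}
Suppose that an orbit of $\Lambda$ is in $D_I$ at time $t_0$ and has a good
visit at time $t>t_0$. This return defines a branch. So at time $t_0$ the orbit
is in the domain of a letter which ends no later than $t$. Repeating the
argument, the segment from $t_0$ to $t$ is a concatenation of letters. This
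proves the first two statements.

A marker determines all later markers and letters. So two different codings of
one orbit have no marker in common before some time. With finitely many
letters, each coding has a marker in every time window of a fixed length. Such
a window contains a bounded number of crossings of $D$, and this bounds the
number of codings.
\end{proof}

By the choice of $z$, almost every orbit for $\nu$ visits
$G_{4\kappa}\cap D_I$ with positive frequency. Two such visits define a branch.
By Lemma~\ref{branch}(1), its fixed point $z_\gamma$ belongs to
$G_{2\kappa}\cap D_I$. We denote its periodic orbit by $\gamma$. The slack
between $2\kappa$ and $\kappa$ has two consequences.

\begin{lemma}\label{visit}
Points of $W^u(\gamma)\cap D$ on the local unstable curve of $z_\gamma$, and
close to $z_\gamma$, lie in $G_\kappa\cap D_I$. If $q\in\Lambda\cap
W^s(\gamma)$ and $\kappa',t_0>0$, then all points of $G_{\kappa'}$ close enough
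to $q$ have a good visit after time $t_0$. In particular every orbit homoclinic
to $\gamma$ is coded.
\end{lemma}

\begin{proof}
In the first case the whole backward orbit stays close to $\gamma$. In the
second, choose a passage of the orbit of $q$ near $z_\gamma$ which ends a very
long stay near $\gamma$. Nearby points share this stay. During the stay the
inequality defining $G_\kappa$ holds because $z_\gamma\in G_{2\kappa}$. For
earlier times it follows from membership in $G_{\kappa'}$, once the stay is
long enough.
\end{proof}

\section{The equilibrium state}\label{sec:eq}

\begin{theorem}\label{gibbs}
Under the hypotheses of Theorem~\ref{thA} there is a unique equilibrium state
$\mu$. In the scheme built from $\nu=\mu$, it is the image of the normalized
suspension of a shift invariant probability measure $m$ on $\Sigma$. Given the
future $y$, the last letter of the past is $a$ with probability $p_a(y)$, where
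\begin{equation}\label{weights}
p_a(y)\asymp p_a,\qquad
\Big|\log\frac{p_a(y)}{p_a(y')}\Big|\le C\theta^{\sep(y,y')},\qquad
\sum_ap_ae^{c_0\tau(a)}<\infty
\end{equation}
for some positive numbers $p_a$ and $c_0$. There are at least two letters.
\end{theorem}

\begin{proof}
Write $P=P(\phi)$. The entropy of a $C^\infty$ flow is upper semicontinuous
\cite{Ne}, so ergodic equilibrium states exist. By \eqref{gap} none is carried
by a singularity. None is carried by a periodic orbit either. Indeed, by
$s$-minimality a periodic orbit has a transverse homoclinic orbit, so it lies
in a nontrivial basic set. On that set the equilibrium state is unique and has
full support \cite{BR}.

\emph{Step 1: the Gibbs measure.} Build the scheme from an ergodic equilibrium
state $\nu$, and put
\[
\Phi(\xi,y)=\int_0^{r(y)}(\phi-P)\big(X_t\pi(\xi,y)\big)\,dt .
\]
If two sequences agree in positions $-n,\dots,n$, with $n\ge0$, the values of
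$\Phi$ differ by at most $C\theta^n$. For a change of past this follows from
contraction along $W_y$. For a change of future it follows from
Lemma~\ref{branch}(4), after a shift in time given by $\psi$. By Sinai's lemma
$\Phi$ is cohomologous, through a bounded function, to a function of the future
with the same property. Let $\Phi(a)$ be a value of $\Phi$ on the sequences
whose future starts with $a$.

Finite-to-one factors preserve entropy. So by Lemma~\ref{greedy} and Abramov's
formula, $\Phi$ has nonpositive pressure on every finite subalphabet. We use
the following theorem for such a potential on a countable full shift
\cite{BS,MU}. The sum $\sum_ae^{\Phi(a)}$ is finite. There is at most one
invariant probability measure $m$ with $\Phi\in L^1(m)$ and
$h_m+\int\Phi\,dm\ge0$. If it exists, it is the Gibbs measure, and it satisfies
the first two conditions in \eqref{weights} with $p_a=e^{\Phi(a)}$.

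Now let $\tilde\nu$ be any ergodic equilibrium state for which almost every
orbit has good visits; $\nu$ is one. The canonical coding lifts $\tilde\nu$ to
an invariant probability measure on the suspension, with entropy no smaller.
The induced measure on $\Sigma$ has $\int r<\infty$ and $h+\int\Phi\ge0$. So it
is the Gibbs measure, and $\tilde\nu=\nu$. As $\nu$ is not periodic, there are
at least two letters.

\emph{Step 2: uniqueness.} Let $\nu'$ be another ergodic equilibrium state,
with its own scheme and periodic orbit $\gamma'$. By $s$-minimality the local
unstable curve of $z_\gamma$ in $D$ contains a point $q\in W^s(\gamma')$ close
to $z_\gamma$. By Lemma~\ref{visit}, $q$ has a neighborhood $N$ such that every
point of $N\cap G_{\kappa/2}$ has a good visit for the scheme of $\nu'$.

The same curve contains a point of $N$ homoclinic to $\gamma$. It is a good
visit for the scheme of $\nu$, hence a marker of a coded orbit. A small
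cylinder around its code projects into $N\cap G_{\kappa/2}$ and has positive
Gibbs measure. By ergodicity, $\nu$-almost every orbit has good visits for the
scheme of $\nu'$. Step 1 gives $\nu=\nu'$. We write $\mu$ for this measure.

\emph{Step 3: exponential tails.} Let $Z_n$ be the sum of $p_a$ over the
letters with $n\le\tau(a)<n+1$. Suppose that $\log Z_n\ge-o(n)$ along a
subsequence. Take finitely many of these letters carrying half of $Z_n$, and
the Bernoulli measure on them with weights proportional to $p_a$. It has
$h+\int\Phi\ge\log Z_n-C$. Its suspension projects to an invariant measure
$\nu_n$ with $h_{\nu_n}+\int\phi\,d\nu_n\ge P-o(1)$. By upper semicontinuity
and uniqueness, $\nu_n\to\mu$.

Let $\mathcal Q$ be a short open flow box over $D_I$, and let $\bar p\in D_I$
be the projection of $p\in\mathcal Q$. For $\nu_n$ the markers are at least
$n-C$ apart, so Lemma~\ref{greedy} gives
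\begin{equation}\label{rare}
\nu_n\{p\in\mathcal Q:\bar p\in G_\kappa\}\to0 .
\end{equation}
On the other hand $m_0=\mu\{p\in\mathcal Q:\bar p\in G_{4\kappa}\}$ is
positive. For each $L$ the set
\[
O_L=\{p\in\Lambda\cap\mathcal Q:\ |X(X_{-t}\bar p)|>\kappa e^{-\lambda t/4}
\text{ for }0\le t\le L\}
\]
is open in $\Lambda$, so $\liminf\nu_n(O_L)\ge m_0$.

Fix $\eps>0$. If $p\in O_L$ and $\bar p\notin G_\kappa$, then
$|X(X_{-t}\bar p)|<\kappa e^{-\lambda t/4}$ for some $t>L$. Recall that
$\log|X|$ is Lipschitz along orbits. So, if $L$ is large, the orbit of $p$
spends a fraction at least $c$ of the interval $[-t,0]$ in $\{|X|\le\eps\}$,
where $c$ does not depend on $\eps$. By the maximal ergodic inequality these
points $p$ have $\nu_n$-measure at most $c^{-1}\nu_n\{|X|\le\eps\}$. The upper
limit of this is at most $c^{-1}\mu\{|X|\le\eps\}$, which is less than $m_0/2$
for small $\eps$. This contradicts \eqref{rare}. Hence $Z_n$ decays
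exponentially.
\end{proof}

We write $m^+$ for the law of the future, $m^+_w$ for this law conditioned on
the prefix $w$, and $m_y$ for the law of the past given the future $y$. Each
$m_y$ satisfies (H1), and $dm_y/dm_{y'}=1+O(\theta^{\sep(y,y')})$. Moreover
$e^{c_0\tau}$, evaluated on the sum of $k$ consecutive letters, has expectation
at most $C^k$. The same bound holds after conditioning on a prefix.

\begin{lemma}\label{frost}
There is $\delta_0>0$ such that for every word $w$, every $s\in[s_-,s_+]$,
every $R\ge1$ and every interval $J$ of length $U(w)/R$,
\[
m^+_w\{y:u_y(s)\in J\}\le CR^{-\delta_0}.
\]
\end{lemma}

\begin{proof}
Consider the words $w'$ of length $k$. The strips $D_{I_{ww'}}$ cut the
horizontal segment at height $s$ in disjoint intervals of length
$\asymp U(w)U(w')$. At most two of those which are longer than $J$ can meet
$J$, and each has $m^+_w$-measure at most $C\theta^k$. The others have
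$\tau(w')\ge c\log R-C$, and total measure at most $C^{k+1}R^{-c}$. Take $k$ to
be a small multiple of $\log R$.
\end{proof}

\section{The template}\label{sec:template}

\subsection{Normal forms along strong stable manifolds}

\begin{lemma}\label{normal}
There is an integer $K_0$ with the following property. For each regular point
$p\in\Lambda$ there are a $C^\infty$ coordinate $x$ on $W^{ss}(p)$ and
$C^\infty$ covector fields $\zeta,\beta$ along $W^{ss}(p)$ such that:
\begin{enumerate}
\item $\zeta$ and $\beta$ annihilate $TW^{ss}(p)$, $\zeta$ never vanishes,
$\zeta(X)=0$ and $\beta(X)=1$;
\item up to signs, these objects depend continuously on $p$, with all
derivatives, on compact pieces of the manifolds;
\item if $X_tW^{ss}(p)=W^{ss}(p')$ and $x',\zeta',\beta'$ are the objects at
$p'$, then $x'\circ X_t$ is an affine function of $x$, and
\[
X_t^*\zeta'=J\zeta,\qquad X_t^*\beta'=\beta+Q(x)\zeta,
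\]
where $J$ is a constant and $Q$ is a polynomial of degree at most $K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write \eqref{chart} along the forward orbit of $p$, with an index $j$ for the
point $X_jp$. Let $g^n$ be the composition of $n$ steps on the $s$-axis. It is
a composition of uniformly smooth one-dimensional maps with exponential
contraction, so each of its derivatives is $O(|a_n|)$. Hence
\[
x=\lim_{n\to\infty}\frac{g^n}{a_n},\qquad
\zeta=\prod_{j\ge0}\frac{\partial_uf_j(0,g^j(s))}{\partial_uf_j(0,0)}\;du
\]
converge with all derivatives. They satisfy $x_j\circ X_j=a_jx$ and
$X_j^*\zeta_j=b_j\zeta$.

At step $j$ we have $X_1^*dt=dt+k_j(x_j)\zeta_j$ along the axis, with $k_j$
uniformly smooth. Therefore
\[
X_n^*dt=dt+\sum_{j<n}b_jk_j(a_jx)\,\zeta .
\]
Since $|b_j|\le e^{Cj}$ and $|a_j|\le Ce^{-\lambda j}$, we can fix $K_0$ such
that $e^{Cj}|a_j|^{K_0+1}$ decays exponentially. Let $\tilde k_j$ be $k_j$
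minus its Taylor polynomial of degree $K_0$ at $0$. Then
\[
\beta=dt+\sum_{j\ge0}b_j\tilde k_j(a_jx)\,\zeta
\]
converges with all derivatives, and
$X_1^*\beta_1-\beta=(k_0-\tilde k_0)(x)\zeta$ is a polynomial multiple of
$\zeta$. By \eqref{rates}, every compact piece of $W^{ss}(p)$ eventually enters
the charts along the orbit of $p$. These relations therefore extend
$x,\zeta,\beta$ to the whole manifold. This proves (1) and (2), and (3) for
$t=1$ and $p'=X_1p$.

Suppose that we use any other uniformly smooth charts along the forward orbit
of the manifold. Then $x$ changes by an affine map and $\zeta$ by a constant
factor, because the distortion of the change of charts on the shrinking pieces
tends to zero. The two choices of $dt$ at step $n$ differ by $k(x_n)\zeta_n$,
with $k$ uniformly smooth. The pull-back is $b_nk(a_nx)\zeta$, and the
derivative of order $K_0+1$ of its coefficient tends to zero. So $\beta$
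changes by a polynomial multiple of $\zeta$ of degree at most $K_0$. In the
situation of (3), the charts along the orbit of $p'$, moved by a bounded time,
are such a choice. This proves (3).
\end{proof}

For $q\in\bigcup_\kappa G_\kappa$ let $\alpha_q$ be the covector with kernel
$E^s_q\oplus E^u_q$ and $\alpha_q(X)=1$. It is invariant under the flow and
continuous on each $G_\kappa$. At the points of $W^{ss}(p)$ where $\alpha$ is
defined, the \emph{template} $T$ is given by
\[
\alpha=\beta+T\zeta .
\]
In the situation of Lemma~\ref{normal}(3), invariance of $\alpha$ gives
\begin{equation}\label{selfsim}
T=J\cdot(T'\circ X_t)+Q(x).
\end{equation}

\subsection{The template is not a polynomial}

\begin{proposition}\label{nonpoly}
On the set of points of $W^{ss}(z_\gamma)$ which are homoclinic to $\gamma$,
the template does not coincide with any polynomial in $x$.
\end{proposition}

\begin{proof}
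Suppose that it coincides with a polynomial of degree at most $K$, where
$K\ge K_0$. By \eqref{selfsim} the same is then true on $W^{ss}(p)$ for every
$p\in\Lambda\cap W^s(\gamma)$. Let $e$ be a point on a separatrix of a
singularity $\sigma$.

\emph{Step 1: $\alpha$ is bounded on $W^u(\gamma)$ near $e$.} Take $K+1$ arcs
in $W^{uu}(z_\gamma)$ such that no orbit meets two of them. By $s$-minimality
$W^s(e)$ meets each arc. So $W^{ss}(e)$ meets the surface $W^u(\gamma)$ in
distinct points $e_0,\dots,e_K$. These intersections are transverse, since the
surface is tangent to $E^{cu}$.

For $p\in\Lambda$ near $e$, the curve $W^{ss}(p)$ therefore meets fixed small
disks of $W^u(\gamma)$ around the $e_i$. On these disks $\alpha$ is bounded. By
Lemma~\ref{normal}(2), at the $K+1$ intersection points the template of $p$ is
bounded, and the values of $x$ are bounded and uniformly separated. If $p$ is
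homoclinic to $\gamma$, so are these points. Lagrange interpolation then bounds
$T(p)$, and hence $\alpha_p$, uniformly. By $s$-minimality the homoclinic
points are dense in the surface $W^u(\gamma)$, along which $\alpha$ is
continuous. This proves Step 1.

\emph{Step 2: this is impossible.} By $s$-minimality an arc of
$W^{uu}(z_\gamma)$ crosses $W^s(\sigma)$, and it does so transversely. Take the
half of this arc which follows the separatrix of $e$ after passing near
$\sigma$. Parametrize it as $q(\ell)$, $0<\ell<\ell_0$, with
$q(0)\in W^s(\sigma)$. The orbit of $q(\ell)$ reaches a small cross-section
through $e$ at a time $t(\ell)$, at a point $e(\ell)$. As $\ell\to0$ we have
$e(\ell)\to e$ and $t(\ell)\to\infty$. Now
\[
e'(\ell)=DX_{t(\ell)}q'(\ell)+t'(\ell)X,
\]
and the first term lies in $E^u$. So $t'(\ell)=\alpha(e'(\ell))$, and Step 1
gives $|t'|\le C|e'|$ for small $\ell$.

The vector $e'(\ell)$ is nonzero and lies in the intersection of $E^{cu}$ with
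the tangent plane of the section. This line field is continuous, so near $e$
the curve $e(\ell)$ is a graph with bounded slope and has finite length. Hence
$t(\ell)$ is bounded, a contradiction.
\end{proof}

\subsection{The spaces of phases}

For a future $y$, let $x_y(\xi)$ and $T_y(\xi)$ be the values at $\pi(\xi,y)$
of the coordinate and the template of $W^{ss}(y)$. These functions are bounded.
They are uniformly continuous in $(\xi,y)$, in the sense that their oscillation
on cylinders tends to zero uniformly with the depth. For $K\ge K_0$ let
\[
V_y=\operatorname{span}\{T_y,\,x_y,\,x_y^2,\dots,x_y^K\}
\quad\text{modulo constants}.
\]
For a word $v$, the function $\xi\mapsto x_y(\xi v)$ is an affine function of
$x_{vy}(\xi)$, with slope of modulus $\asymp S(v)$. By \eqref{selfsim},
\begin{equation}\label{Tv}
T_y(\xi v)=J_v^{-1}T_{vy}(\xi)+Q_v\big(x_{vy}(\xi)\big),
\qquad|J_v|\asymp1/U(v).
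\end{equation}
Here $J_v$ and $Q_v$ depend on $v$ and $y$ only, and $\deg Q_v\le K_0$. The
size of $J_v$ comes from Lemma~\ref{branch}(3), since $\zeta$ has norm
$\asymp1$ on $W_y$. The coefficients of $Q_v$ are at most $e^{C\tau(v)}$,
because $\|DX_t\|\le e^{Ct}$. Thus $f\mapsto f(\cdot\,v)$ maps $V_y$ onto
$V_{vy}$. In the given generators, its matrix and the inverse matrix have
entries at most $e^{C\tau(v)}$.

\begin{lemma}\label{spaces}
Fix $K\ge K_0$. The oscillation norm on $V_y$ is equivalent to the norm of the
vector of coefficients, and $V_y$ satisfies \textup{(H2)--(H4)}, uniformly
in $y$.
\end{lemma}

\begin{proof}
By Proposition~\ref{nonpoly} there are $K+2$ homoclinic points in
$W^{ss}(z_\gamma)$ at which the values of $1,x,\dots,x^K,T$ form an invertible
matrix. The flow preserves this property. Apply a large multiple of the period
of $\gamma$. By Lemmas~\ref{greedy} and \ref{visit}, the points become
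$\pi(\xi_i,y_0)$, up to a common shift in time, where $y_0$ is the future of
$z_\gamma$.

By continuity, the matrix at the points $\pi(\xi_i,y)$ has a uniformly bounded
inverse for all $y$ which start with a suitable prefix $w_0$ of $y_0$. For an
arbitrary $y$, apply this to $w_0y$ and use \eqref{Tv} with the fixed word
$w_0$. We find that the differences of the values of $f\in V_y$ at the pasts
$\xi_iw_0$ control its coefficients. This proves the equivalence of norms.

Since $\|f\|_v$ is the norm of $f(\cdot\,v)$ in $V_{vy}$, it suffices to check
(H2)--(H4) for the empty word $v$. We have just proved (H4). Condition (H2)
follows from the bound on the inverse matrix above, and (H3) from uniform
continuity of $T_y$ and $x_y$.
\end{proof}

\section{Decay of correlations for the flow}\label{sec:decay}

\subsection{Oscillation of the temporal distance}

\begin{lemma}\label{first}
There is $\delta_1\in(0,1]$ with the following property. Let $y,y'$ start with
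the word $w$, and let $Z=(u_{y'}-u_y)\partial_u+(t_{y'}-t_y)\partial_t$,
regarded as a vector field along $W_y$. Then for every past $\xi$
\[
\psi(\xi,y')-\psi(\xi,y)=-\alpha_{\pi(\xi,y)}(Z)+O\big(U(w)^{1+\delta_1}\big).
\]
\end{lemma}

\begin{proof}
Put $U=U(w)$, $q=\pi(\xi,y)$ and $q'=\pi(\xi,y')$, and let $s,s'$ be their
heights. Their projections to $D$ are at distance $O(U)$. The point
$q'+(\psi(\xi,y')-\psi(\xi,y))\partial_t$ lies on the strong unstable curve
through $q$. This curve is $C^2$ and tangent to $\ker\alpha_q$, so
\[
\psi(\xi,y')-\psi(\xi,y)=-\alpha_q(q'-q)+O(U^2).
\]
The vector $q'-q$ is the sum of $Z(s')$ and a chord of $W_y$ of length $O(U)$
starting at $q$. On that chord $\alpha_q$ is $O(U^2)$. Finally, H\"older
continuity of the stable manifolds gives $\|Z\|_{C^0}\le CU^{2\delta_1}$.
Interpolation with the $C^2$ bound gives $\|Z\|_{C^1}\le CU^{\delta_1}$. Hence
$Z(s')=Z(s)+O(U^{1+\delta_1})$.
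\end{proof}

\begin{proposition}\label{osc}
There are $C,\delta>0$ such that for $|b|\ge1$ and all measurable functions $f$
on $\Sigma^-$ and $g$ on $\Sigma^+$ with $|f|,|g|\le1$,
\[
\Big|\int f(\xi)g(y)e^{ib\psi(\xi,y)}\,dm(\xi,y)\Big|\le C|b|^{-\delta}.
\]
\end{proposition}

\begin{proof}
We may assume that $b$ is large and positive. By Lemma~\ref{branch}(2) there is
$c_1\in(0,1]$ such that $S(v)\le CU(v)^{c_1}$ for all words. Put
$\eps=\delta_1/4$ and $\eps'=c_1\eps/10$, and fix $K$ with $5\eps'(K+1)\ge2$.
We use the spaces $V_y$ of degree $K+K_0$.

\emph{Step 1: localization.} Let $w$ be the shortest prefix of the future with
$U(w)\le b^{-1+\eps}$. Let $v$ be the shortest suffix of the past with
$U(v)\le b^{-\eps+3\eps'}$. Both have length $O(\log b)$. By the exponential
tails, outside a set of measure $Cb^{-\delta}$ we have $|w|\ge c\log b$ and
\[
U(w)\ge b^{-1+\eps-\eps'},\qquad U(v)\ge b^{-\eps+2\eps'}.
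\]
Indeed, the last two bounds can fail only if one of $O(\log b)$ letters has
$\tau(a)\ge c\log b$. We fix such a pair $v,w$. Then
\begin{equation}\label{sizes}
b^{\eps'}\le bU(w)U(v)\le b^{3\eps'},\qquad S(v)\le Cb^{-5\eps'},\qquad
bU(w)^{1+\delta_1}\le b^{-\eps'}.
\end{equation}
Choose a future $y_w$ starting with $w$. Up to a relative error
$O(\theta^{|w|})$, the measure $m$ conditioned on $v$ and $w$ is the image of
$m_{vy_w}\times m^+_w$ under $(\xi,y)\mapsto(\xi v,y)$. By the Cauchy--Schwarz
inequality it suffices to prove, for every $y$ starting with $w$, that
\begin{equation}\label{goal}
\int\Big|\int e^{ib(\psi(\xi v,y')-\psi(\xi v,y))}\,dm_{vy_w}(\xi)\Big|
\,dm^+_w(y')\le Cb^{-\delta}.
\end{equation}

\emph{Step 2: the phase is close to $V_{vy}$.} By Lemma~\ref{first}, the phase
in \eqref{goal} equals
\[
-b\big(\beta(Z)+T\,\zeta(Z)\big)+O(b^{-\eps'}),
\]
evaluated at $\pi(\xi v,y)$. The functions $\beta(Z)$ and $k:=\zeta(Z)$ are
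smooth on $W_y$, with uniform bounds of every order. Moreover
$k=(u_{y'}-u_y)\zeta(\partial_u)$, where $|\zeta(\partial_u)|\asymp1$. So
$|k|\le CU(w)$ on all of $W_y$. Interpolation with a derivative of high order
gives $|k'|\le CU(w)^{1-\eps'}$.

The points $\pi(\xi v,y)$ lie in an arc of $W_y$ of length $O(S(v))$. Fix one
of them, at height $s_0$, independently of $y'$. By \eqref{Tv},
\[
\beta(Z)+Tk=\beta(Z)+Q_v\,k+J_v^{-1}T_{vy}(\xi)\,k .
\]
The values of $Q_v$ at these points are bounded, again by \eqref{Tv}. In the
first two terms, replace $\beta(Z)$ and $k$ by their Taylor polynomials of
degree $K$ in the coordinate $x$, at the chosen point. This changes the phase
by $O(bS(v)^{K+1})=O(b^{-1})$. In the last term replace $k$ by $k(s_0)$. By
\eqref{sizes} this changes the phase by
\[
O\big(bU(v)S(v)U(w)^{1-\eps'}\big)=O(b^{3\eps'-5\eps'+\eps'})=O(b^{-\eps'}).
\]
So, up to an additive constant and an error $O(b^{-\eps'})$, the phase is a
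function $f_{y'}\in V_{vy}$. It satisfies $\|f_{y'}\|\le Cb$, and its
coefficient on $T_{vy}$ is
\[
-bJ_v^{-1}\,\zeta(\partial_u)(s_0)\,\big(u_{y'}(s_0)-u_y(s_0)\big).
\]

\emph{Step 3: conclusion.} Let $\eta$ be the law of $f_{y'}$ under $m^+_w$. By
Lemma~\ref{spaces}, on a unit ball of $V_{vy}$ the coefficient on $T_{vy}$
varies by a bounded amount. So $u_{y'}(s_0)$ is confined to an interval of
length $C/(bU(v))\le CU(w)b^{-\eps'}$. By Lemma~\ref{frost}, every unit ball
has $\eta$-measure at most $Cb^{-\delta_0\eps'}$. Proposition~\ref{flat},
applied with $R=Cb$ and the exponent $\delta_0\eps'/2$, gives \eqref{goal}.
\end{proof}

\subsection{Transfer operators}

Fix $\theta<1$ close to $1$. Let $|f|_\theta$ be the Lipschitz constant of a
function on $\Sigma^+$ for the distance $\theta^{\sep}$. For $|b|\ge1$ put
$\|f\|_b=\|f\|_\infty+|f|_\theta/|b|$. Define
\[
\cL_sf(y)=\sum_ap_a(y)e^{-sr(ay)}f(ay).
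\]
By \eqref{weights} this is a holomorphic family of bounded operators on the
Lipschitz functions for $|\re s|<c_0$. Also $\|\cL_s\|_b\le C$ when
$|\re s|\le c_0/2$ and $|\im s-b|\le c_0$.

We recall the standard facts for Gibbs--Markov maps \cite{AD}. The operator
$\cL_0$ has a spectral gap, with leading projection $f\mapsto\int f\,dm^+$.
Each $\cL_{ib}$ has essential spectral radius less than $1$, and for $|b|\ge1$
\begin{equation}\label{LY}
\|\cL^n_{ib}f\|_\infty\le\|f\|_\infty,\qquad
|\cL^n_{ib}f|_\theta\le C|b|\,\|f\|_\infty+C\theta^n|f|_\theta .
\end{equation}

\begin{proposition}\label{resolvent}
There is $c>0$ such that $(1-\cL_s)^{-1}$ is holomorphic on $|\re s|\le c$,
except for a simple pole at $s=0$. Its norm is at most $|s|^C$ when $|s|$ is
large.
\end{proposition}

\begin{proof}
Let $|b|$ be large, $\|f\|_b\le1$, $|g|\le1$ and $n\ge A\log|b|$, where $A$ is
a large constant. Write a past as $\xi v$ with $|v|=n$. Then
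\[
\int g\,\cL_{ib}^nf\,dm^+=\int g(y)e^{-ibr_n(vy)}f(vy)\,dm(\xi v,y).
\]
As $y$ varies, $f(vy)$ and $b\psi(\xi,vy)$ vary by $O(|b|\theta^n)$. By
\eqref{roof}, up to this error the integrand is $g(y)e^{ib\psi(\xi v,y)}$ times
a function of the past of modulus at most $1$. Proposition~\ref{osc} gives
\[
\int|\cL^n_{ib}f|\,dm^+\le C|b|^{-\delta}.
\]
We have $|\cL_{ib}^nh|\le\cL_0^n|h|$, and $\cL_0$ has a spectral gap. So $n$
further iterates give the same bound in the supremum norm. By \eqref{LY},
another $n$ iterates give it in the norm $\|\cdot\|_b$. Thus, after increasing
$A$ and decreasing $\delta$,
\begin{equation}\label{axis}
\|\cL_{ib}^n\|_b\le|b|^{-\delta}\qquad\text{for }n\ge A\log|b|.
\end{equation}

Fix $n=\lceil2A\log|b|\rceil$. The function $s\mapsto\log\|\cL^n_s\|_b$ is
subharmonic on the disk $|s-ib|\le c_0/2$. It is at most $C\log|b|$ on the
disk, and at most $-\frac\delta2\log|b|$ on the vertical diameter. The
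two-constants theorem on each half-disk gives $\|\cL_s^n\|_b\le\frac12$ for
$\im s=b$ and $|\re s|\le c$, with $c$ independent of $b$. Hence
$\|(1-\cL_s)^{-1}\|_b\le2\sum_{k<n}C^k\le|b|^C$ for these $s$.

It remains to consider bounded $b$. Suppose that $\cL_{ib}f=f$ with $b\ne0$ and
$f\ne0$. Then $|f|$ is constant, and $f(y)=e^{-ibr(ay)}f(ay)$ for all $a$ and
$y$. So $\cL_{ikb}f^k=f^k$ for every $k$, which contradicts \eqref{axis}.
Therefore $1-\cL_{ib}$ is invertible for $b\ne0$. At $s=0$ the leading
eigenvalue is simple and has derivative $-\int r\,dm^+\ne0$. The result follows
by compactness, after decreasing $c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thA}}

We use the Laplace transform, as in \cite{Po,Do}. We may assume that the
exponent $\alpha$ is small and that $\|A\|_{C^\alpha},\|B\|_{C^\alpha}\le1$.
Let $C(t)$ be the correlation to be estimated. It is $\alpha$-H\"older in $t$,
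with a uniform constant.

For $t_0>0$ define
\[
\tilde A(y,u)=A(X_{t_0+u}y)-\text{const},\qquad
\tilde B(y,u)=B(X_{t_0+u}y),\qquad 0\le u<r(y),
\]
where $y$ is regarded as a point of $\Gamma$. These are functions on the
suspension semiflow over $\Sigma^+$, and the constant is chosen so that
$\tilde A$ has mean zero. Let $\rho(t)$ be their correlation. The points $y$
and $\pi(\xi,y)$ lie on $W_y$, and $C(t)$ does not change when both observables
are composed with $X_{t_0}$. Hence
\begin{equation}\label{approx}
|C(t)-\rho(t)|\le Ce^{-ct_0}\qquad\text{for all }t\ge0 .
\end{equation}
For $\re s>0$ the Laplace transform of $\rho$ is
\[
\hat\rho(s)=E(s)+\frac1{\int r\,dm^+}\int B_s\cdot(1-\cL_s)^{-1}\cL_sA_s\,dm^+,
\]
where
\[
A_s(y)=\int_0^{r(y)}e^{su}\tilde A(y,u)\,du,\qquad
B_s(y)=\int_0^{r(y)}e^{-su}\tilde B(y,u)\,du .
\]
The term $E(s)$ is the contribution of the orbit segments which do not reach
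the roof. By the exponential tails, $E(s)$ and $B_s\in L^1(m^+)$ are
holomorphic and bounded in a strip around the imaginary axis. Next,
\[
|A(X_{t_0+u}y)-A(X_{t_0+u}y')|\le Ce^{C\alpha(t_0+u)}|y-y'|^\alpha .
\]
For small $\alpha$, and $\theta$ close enough to $1$, it follows from
\eqref{weights} that $\cL_sA_s$ has Lipschitz norm at most $C(1+|s|)e^{Ct_0}$
in such a strip. Finally $\int\cL_0A_0\,dm^+=0$, so the pole at $s=0$ cancels.
By Proposition~\ref{resolvent}, $\hat\rho$ is holomorphic on $|\re s|\le c$ and
bounded there by $Ce^{Ct_0}(1+|s|)^C$.

Let $\chi$ be a smooth probability density supported in $[0,1]$, and put
$\chi_h=h^{-1}\chi(\cdot/h)$ for $0<h<1$. Extend $\rho$ by zero to negative
times. The Laplace transform of $\rho*\chi_h$ is $\hat\rho(s)\hat\chi(hs)$, and
$\hat\chi$ decays faster than any power in vertical strips. Moving the line of
inversion to $\re s=-c$ gives
$|\rho*\chi_h(t)|\le Ce^{Ct_0}h^{-C}e^{-ct}$. With \eqref{approx} we obtain,
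for $t\ge1$,
\[
|C(t)|\le C\big(e^{-ct_0}+h^\alpha+e^{Ct_0}h^{-C}e^{-ct}\big).
\]
Take $t_0=\eps t$ and $h=e^{-\eps t}$ with $\eps$ small. Together with
Theorem~\ref{gibbs}, this proves Theorem~\ref{thA}. \qed

\section{Attractors with dense stable manifolds}\label{sec:min}

In this section $\Lambda$ is any singular-hyperbolic attractor. We use the
global Poincar\'e map of \cite{APPV}, in the form proved in
\cite[Sections 3--7]{AM2}. There is a finite union $\Xi$ of cross-sections,
foliated by stable leaves, whose interior is crossed infinitely often by every
half-orbit in $\Lambda$ that does not converge to a singularity. The map $R$
given by the first hit after a fixed large time preserves the leaves. Outside
finitely many \emph{break points}, it induces a $C^1$ expanding map $\bar R$ on
the space of leaves, which is a finite union of intervals.

\begin{lemma}\label{dense}
Let $p\in\Lambda$ be a regular point. Suppose that its orbit is not periodic,
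and is not a separatrix contained in the stable manifold of a critical element.
Then $W^s(p)$ meets every $cu$-arc.
\end{lemma}

\begin{proof}
A piece of a given $cu$-arc flows to an arc in $\Xi$, lying over an open
interval $I$. Let $O=\bigcup_{n\ge0}\bar R^n(I)$. It suffices to show that the
orbit of $p$ crosses $\Xi$ over $O$.

The open set $O$ has finitely many components. To see this, consider the
finitely many components which contain a break point, and cut them at the break
points. Let $\ell>0$ be a lower bound for $|I|$ and for the lengths of the
images of these pieces. Every other component is mapped onto an interval at
least as long as itself. By induction on the first $n$ for which a component
meets $\bar R^n(I)$, all components have length at least $\ell$. Hence
$\overline O\setminus O$ is finite.

A dense forward orbit meets each leaf at most once, and it crosses $\Xi$ over
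$I$ at arbitrarily late times. Starting from a late crossing, all its
$R$-iterates lie over $O$. This orbit approximates every segment of the orbit
of $p$. Consider a time window of fixed large length which ends just after the
orbit of $p$ crosses the interior of $\Xi$. By the definition of $R$, every
approximating segment contains an $R$-iterate. In the limit, the orbit of $p$
meets the closure of $\Xi$ over $\overline O$ during this window.

If $p$ is not on a separatrix, there are infinitely many disjoint windows in
the past. If none of the resulting crossings lies over $O$, infinitely many of
them lie on one leaf. That leaf is then contracted into itself, and $p$ lies on
the periodic orbit through it, which is excluded. If $p$ is on a separatrix, we
use windows in the future. The same argument would put $p$ in the stable
manifold of a periodic orbit, which is also excluded.
\end{proof}

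\begin{proof}[Proof of Theorem~\ref{thB}]
(1) By Lemma~\ref{dense}, only critical elements remain to be considered. A
dense orbit enters an isolating neighborhood of a critical element and comes
arbitrarily close to the element. So the stable manifold of the element
contains a point of $\Lambda$ which is not on it. By hypothesis this point is
not on a separatrix, and Lemma~\ref{dense} applies to it. For a Kupka--Smale
field the hypothesis holds, because a separatrix cannot meet a two-dimensional
stable manifold transversely.

(2) Let $\gamma$ be a periodic orbit, for instance the one obtained in
Section~\ref{sec:scheme} from the physical measure. The surface $W^u(\gamma)$
meets transversely the stable manifold of $\gamma$, that of each singularity,
and $W^{ss}(p)$ for each regular $p\in\Lambda$. Every regular orbit leaves a
fixed small neighborhood of the singularities. By compactness, for $Y$ near $X$
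the continuation $\gamma_Y$ has a homoclinic orbit, and $W^u(\gamma_Y)$ meets
transversely the stable manifold of every point of the new attractor. By
Lemma~\ref{dense}, applied to the homoclinic orbit, every $cu$-arc of $Y$ meets
$W^s(\gamma_Y)$. By the inclination lemma its orbit accumulates on
$W^u(\gamma_Y)$. So it meets all the stable manifolds.

(3) As in \cite{LMP,AMV}, the quotient of the return map is a map $f$ of
$[-1,1]$, increasing on each side of $0$, with $f(0^\pm)=\mp1$, $0<f(1)<1$ and
$-1<f(-1)<0$. The locally eventually onto property says that every open
interval has an iterate containing $(0,1)$. Its iterates then cover
$(0,1)\cup f((0,1))=(-1,1)$. Every regular orbit in $\Lambda$ crosses the
section over a point of $(-1,1)$, and $0$ corresponds to $W^s(\sigma)$. This
gives $s$-minimality. The classical Lorenz attractor has these properties by
Tucker's theorem \cite{Tu}; see \cite{LMP,AMV}.
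\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The attractor contains a transverse homoclinic orbit, so its entropy is
positive and $\phi=0$ satisfies \eqref{gap}. For the physical measure take
$\phi=-\frac d{dt}\log|\det DX_t|E^{cu}|$ at $t=0$. This function is H\"older,
since the dominated bundle $E^{cu}$ is H\"older. By Ruelle's inequality and the
entropy formula in \cite{APPV}, $P(\phi)=0$ and the physical measure is an
equilibrium state. Area expansion gives $\phi(\sigma)<0$.
\end{proof}

\section{Logarithm law for equilibrium states}\label{sec:log}

We prove Corollary~\ref{cor2} by the second moment argument of \cite{Ga,GN}.
Write $d=d_\mu(p_0)$ and $B_r=B_r(p_0)$. By monotonicity it suffices to
consider $r=2^{-k}$.

An orbit which enters $B_r$ stays in $B_{2r}$ for a time at least $cr$. So
\[
\mu\{\tau_r\le L\}\le C(L+1)\mu(B_{2r})/r .
\]
This shows that $d\ge1$. If $d>1$, take $L=r^{1-d+\eps}$ with $0<\eps<d-1$; the
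Borel--Cantelli lemma shows that the lower limit is at least $d-1$ almost
everywhere. If $d=1$ this bound is immediate.

Let $0\le\chi\le1$ be a $C/r$-Lipschitz function which equals $1$ on $B_{r/2}$
and vanishes outside $B_r$. Put $A=r^{-1}\int_0^1\chi\circ X_t\,dt$. Since
$p_0$ is regular, $0\le A\le C$. The Lipschitz norm of $A$ is at most
$Cr^{-2}$, and its mean is $M=r^{d-1+o(1)}$. By Theorem~\ref{thA}, its
autocorrelation at time $t$ is at most $C\min\{M,r^{-4}e^{-ct}\}$ in modulus.
Hence $\int_0^LA\circ X_t\,dt$ has mean $LM$ and variance at most
$CLM\log(1/r)$. Chebyshev's inequality gives
\[
\mu\{\tau_r>L+1\}\le\frac{C\log(1/r)}{LM}.
\]
For $L=r^{1-d-\eps}$ this is summable over $k$. So the upper limit is at most
$d-1$ almost everywhere. \qed

\section{Notation used throughout the paper}\label{sec:not}

\begin{description}
\item[$G_\kappa$] points whose backward orbit approaches the singularities
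slowly.
\item[$\xi$, $y$] a past and a future; they label a strong unstable curve and a
strong stable curve $W_y$.
\item[$\tau(w)$, $U(w)$, $S(w)$] the duration, the width and the stable
contraction of the word $w$.
\item[$r$, $\psi$] the roof function, and the time from $W_y$ to the unstable
curve of $\xi$.
\item[$m$, $m^+$, $m_y$] the Gibbs measure, the law of the future, and the law
of the past given the future.
\item[$x$, $\zeta$, $\beta$, $T$] the normal form and the template along a
strong stable manifold.
\item[$\|\cdot\|_v$] the oscillation on the pasts which end with the word $v$.
\item[$\|\cdot\|_b$] the Lipschitz norm on $\Sigma^+$ adapted to the
frequency~$b$.
\end{description}

\end{document}
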